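\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\RG}{R\Gamma}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
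\newcommand{\Perv}{\operatorname{Perv}}
\newcommand{\mPerv}{\mu\!\operatorname{Perv}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\FEt}{\operatorname{FEt}}
\newcommand{\FT}{\operatorname{FT}}
\newcommand{\sing}{\operatorname{SS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cl}{\mathrm{cl}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\setminus}{\smallsetminus}

\title{The codimension-three theorem for \'etale sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a stack of microlocal perverse sheaves on smooth varieties of positive characteristic and prove the codimension-three conjecture for it, answering a question of Beilinson.
The proof uses the Fourier transform to turn microlocal sheaves into local systems near a divisor.
\end{abstract}

\maketitle

\setlength{\parindent}{0em}
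\parskip 0.6em

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\Lambda$ be a finite field of characteristic $\ell\ne p$ containing a primitive $p$th root of unity.
Let $X$ be a smooth variety of dimension $n$ over $k$.\footnote{%
Varieties are separated and of finite type. We write $\D(X)$ for the bounded derived category of constructible $\Lambda$-sheaves. Operations on complexes are derived, and Tate twists are trivialized.}
We write $\dot T^*X$ for the cotangent bundle minus its zero section, and
\[ q:\dot T^*X\to P^*X \]
for the quotient by $\bG_m$.
By \cite[Thm.~1.3]{Bei}, every $F\in\D(X)$ has a singular support $\sing(F)\subseteq T^*X$, which is a closed conical subset of pure dimension $n$.

Over the complex numbers, perverse sheaves themselves can be localized on the cotangent bundle (see \cite{And,Was,GMV}).
The resulting \emph{microlocal perverse sheaves} correspond to regular holonomic microdifferential modules, and they are governed by the following theorem of Kashiwara and Vilonen \cite{KV}.

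\begin{thm}[Codimension three]\label{thm:KV}
Let $\Omega$ be an open subset of the cotangent bundle of a complex manifold, $C\subseteq\Omega$ a closed Lagrangian analytic subset, and $Z\subseteq C$ a closed analytic subset of codimension at least $3$.
Every holonomic microdifferential module on $\Omega\setminus Z$ supported on $C$ extends uniquely to one on $\Omega$ supported on $C$.
\end{thm}

Beilinson asked what the theory of microlocal perverse sheaves should be in characteristic $p$, and whether the codimension-three statement holds for it \cite[\S1.7, Question~(iii)]{Bei}.
In this setting there are no microdifferential operators to appeal to.
Moreover, singular supports need not be Lagrangian, and vanishing cycles depend on the test function \cite{Zho}.

A candidate for the morphisms is available.
Following Kashiwara and Schapira \cite{KS}, Saito \cite{Sai} defined a complex $\mu\sHom(F,G)$ on $T^*X$.
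It carries an action of the inertia group $I$ of $\A^1$ at $0$; we recall it in \S\ref{sec:def}.
Saito, Xiong and Yang \cite{SXY} proved:

\begin{thm}\label{thm:SXY}
For every $F\in\D(X)$, the support of $\mu\sHom(F,F)$ is $\sing(F)$.
\end{thm}

Taking this as input, we answer both parts of Beilinson's question.

\begin{thmX}\label{thm:main}
There is a canonical stack $\mPerv_X$ of $\Lambda$-linear categories on the \'etale site of $P^*X$, and a functor $\mu:\Perv(X)\to\mPerv_X(P^*X)$, with the following properties.
\begin{enumerate}[label={\em(\roman*)},ref={(\roman*)},itemsep=0.4em]
\item\label{it:gen}
\emph{Generation.}
Every object is locally a direct summand of some $\mu F$.
The sheaf $q^*\sHom(\mu F,\mu G)$ is the sheaf of $I$-invariants in $\sH^0\mu\sHom(F,G)|_{\dot T^*X}$.

\item\label{it:ab}
\emph{Exactness.}
The categories $\mPerv_X(\Omega)$ are abelian.
The restriction functors and the functor $\mu$ are exact.

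\item\label{it:et}
\emph{Locality.}
If $X'\to X$ is \'etale, then $\mPerv_{X'}$ is the restriction of $\mPerv_X$, compatibly with $\mu$.

\item\label{it:supp}
\emph{Support.}
The support of $\mu F$ is the projectivization of $\sing(F)$.

\item\label{it:ext}
\emph{Extension.}
Let $\Omega$ be a variety \'etale over $P^*X$, and let $Z\subseteq\Omega$ be a closed subset with $\dim Z\le n-1-c$.
The restriction functor
\[ \mPerv_X(\Omega)\to\mPerv_X(\Omega\setminus Z) \]
is faithful if $c\ge1$, fully faithful if $c\ge2$, and an equivalence if $c\ge3$.
\end{enumerate}
\end{thmX}

\begin{rem}
By \ref{it:gen}, \ref{it:supp} and the case $c=1$ of \ref{it:ext}, the support of every object has pure dimension $n-1$.
Let $C\subseteq\Omega$ be closed of pure dimension $n-1$, and let $Z\subseteq C$ be closed of codimension at least $3$.
Then \ref{it:ext} says that an object on $\Omega\setminus Z$ supported on $C$ extends uniquely to an object on $\Omega$ supported on $C$.
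This is the analogue of Theorem~\ref{thm:KV}.
There is no restriction on $p$ or on the ramification, and the cone over $C$ need not be Lagrangian.
\end{rem}

\begin{rem}
The main tool is a stationary phase theorem in arbitrary dimension (Proposition~\ref{prop:phase}).
On affine space, it embeds the microlocal sheaves whose support is finite under the Gauss map into the local systems on a punctured tubular neighbourhood of the hyperplane at infinity of the dual space.
Extension across codimension three then becomes a theorem of Lefschetz type for finite \'etale covers (Proposition~\ref{prop:lef}).
The plan of moving the support into generic position and then extending a reflexive formal module is that of \cite{KV}.
\end{rem}

\section{Deformation to the tangent bundle}\label{sec:def}

We will use two deformation spaces, and we treat them together.
A \emph{degeneration} consists of a smooth variety $T$, a smooth divisor $D\subset T$, and a groupoid in varieties $s,t:\bG\rightrightarrows T$, subject to the following conditions.
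The maps $s$ and $t$ are smooth of relative dimension $n$.
The subschemes $s^{-1}(D)$ and $t^{-1}(D)$ are equal, and this part $E$ of the groupoid is a vector bundle over $D$, with addition as composition.

Put $U=T\setminus D$.
We write $i$ and $j$ for the inclusions of the parts over $D$ and over $U$, both in $T$ and in $\bG$.
We write $e$ for the unit section, $m$ for the composition, and $\gamma:E^\vee\to D$ for the dual bundle.
The two examples are these.

\begin{enumerate}[label={(\alph*)},itemsep=0.4em]
\item
Let $\bG_X$ be the deformation to the normal bundle of the diagonal of $X$, that is, the tangent groupoid of Connes \cite[II.5]{Con}.
Here $T=X\times\A^1$, with coordinate $\hbar$ on $\A^1$, and $D=\{\hbar=0\}$.
The part over $U$ is $X\times X\times\bG_m$, and $E^\vee=T^*X$.
If $X=V$ is a vector space, then $\bG_V=V\times V\times\A^1$, where $(x,v,\hbar)$ is an arrow from $x$ to $x+\hbar v$.

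\item
Let $V$ be a vector space of dimension $n$, and let $T$ be the projective completion of $U=V^\vee$.
It has homogeneous coordinates $[\xi:\hbar]$, and $D=\{\hbar=0\}$.
Let $\bG_\infty$ be the groupoid of the translation action $\eta\cdot[\xi:\hbar]=[\xi+\hbar\eta:\hbar]$ of $V^\vee$.
The part over $U$ is $U\times U$, and $E=V^\vee\times D$.
We identify $E^\vee$ with $V\times D=P^*V$ through the pairing $-\langle\eta,x\rangle$.\footnote{%
This is a dilatation of the kind used in the ramification theory of Abbes and Saito, who also study the Fourier transform of the specialization to its special fibre \cite{AS}.}
\end{enumerate}

For any degeneration, $\D(\bG)$ is monoidal under convolution and acts on $\D(U)$:
\[ A*B=m_!(\pr_1^*A\otimes\pr_2^*B),\qquad A*F=t_!(j^*A\otimes s^*F). \]
Fix an Artin--Schreier sheaf $\sL$ on $\A^1$, and let $\FT$ be the Fourier--Deligne transform, taken without shift (see \cite[\S1]{Lau}).
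It exchanges additive convolution and tensor product.
Hence the \emph{symbol}
\[ \sigma:\D(\bG)\to\D(E^\vee),\qquad \sigma(A)=\FT(i^*A), \]
is a monoidal functor.
For $F,G\in\D(U)$ put
\[ J(F,G)=j_*\RHom(s^*F,t^!G),\qquad M(F,G)=\sigma J(F,G). \]
By adjunction,
\begin{equation}\label{eq:rep}
\Hom(A,J(F,G))=\Hom(A*F,G).
\end{equation}
So the $J(F,G)$ are the internal morphism objects for the action, and they have an associative and unital composition.
Applying $\sigma$ gives an associative and unital composition
\begin{equation}\label{eq:comp}
M(G,H)\otimes M(F,G)\to M(F,H),
\end{equation}
analogous to the one in \cite[\S4.4]{KS}.

\begin{lem}\label{lem:pull}
Let $f:\bG'\to\bG$ be a morphism of groupoids between degenerations, with $T'\to T$ smooth and $D'=D\times_TT'$.
Suppose that $\bG'\to\bG\times_{s,T}T'$ is \'etale and restricts to an isomorphism of vector bundles $E'\simeq E\times_DD'$.
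Then $M(f^*F,f^*G)\simeq f^*M(F,G)$, compatibly with composition and units.
\end{lem}

\begin{proof}
Smooth base change gives $J(f^*F,f^*G)\simeq f^*J(F,G)$.
The composition is adjoint to a map
\[ \pr_1^*J(G,H)\otimes\pr_2^*J(F,G)\to m^!J(F,H). \]
Since $m^!j_*=j_*m^!$, this map is determined by its restriction over $U$.
There it is the composition pairing of $\RHom$, which commutes with smooth pull-back.
The same argument applies to the unit.
Finally, $\sigma$ commutes with base change along $D'\to D$.
\end{proof}

In example~(a), we regard $F,G\in\D(X)$ as complexes on $X\times\bG_m$.
The complex $\mu\sHom(F,G)$ is defined in the same way as $M(F,G)$, with $i^*j_*$ replaced by the nearby cycle functor, as in Verdier's specialization \cite{Ver}.
Therefore
\begin{equation}\label{eq:inertia}
M(F,G)=\RG(I,\mu\sHom(F,G)).
\end{equation}

\begin{lem}\label{lem:depth}
Let $F,G\in\Perv(X)$.
Then $\mu\sHom(F,G)$ and $M(F,G)$ lie in $\D^{\ge0}$ and are supported on $\sing(F)\cup\sing(G)$.
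Let $Z$ be a closed subset of a variety $\Omega$ \'etale over $T^*X$.
Restriction of sections of $\sH^0M(F,G)$ from $\Omega$ to $\Omega\setminus Z$ is injective if $\dim Z\le n-1$, and bijective if $\dim Z\le n-2$.
\end{lem}

\begin{proof}
The bound on the support is Theorem~\ref{thm:SXY} for $F\oplus G$, together with \eqref{eq:inertia}.
The complex $\RHom(s^*F,t^!G)$ is the pull-back of the perverse sheaf $\mathbb{D}F\boxtimes G$ on $X\times X$ \cite[Exp.~III, 3.1.1]{SGA5}.
Nearby cycles and $\FT[n]$ are t-exact \cite[4.5]{Ill}, \cite[1.3.2.3]{Lau}, so $\mu\sHom(F,G)[n]$ is perverse.
Hence, for any closed subset $Z$, its local cohomology along $Z$ vanishes in degrees below $-\dim Z$.
By \eqref{eq:inertia}, the local cohomology along $Z$ of both $\mu\sHom(F,G)$ and $M(F,G)$ vanishes in degrees below $n-\dim Z$.

Taking for $Z$ the support shows that both complexes lie in $\D^{\ge0}$.
In particular $H^0(\Omega,M(F,G))=\Gamma(\Omega,\sH^0M(F,G))$.
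The last assertion now follows from the long exact sequence of local cohomology.
\end{proof}

\section{The Fourier transform}

Let $V$ be a vector space of dimension $n$.
For $F\in\D(V)$ put $\hat F=\FT(F)[n]$.
Write $M_\infty$ for the functor $M$ attached to $\bG_\infty$.

\begin{prop}\label{prop:fourier}
For $F,G\in\D(V)$ there is a natural isomorphism
\[ M(F,G)|_{\dot T^*V}\simeq q^*M_\infty(\hat F,\hat G), \]
compatible with the compositions \eqref{eq:comp}.
\end{prop}

\begin{proof}
We first compare $\bG_V$ with $\bG_{V^\vee}$.
On the latter we use coordinates in which $(\xi,\eta,\hbar)$ is an arrow from $\xi-\hbar\eta$ to $\xi$, and we form symbols with the pairing $-\langle\eta,x\rangle$.
We write pairings as products, and direct images with compact support as integrals.
Define
\begin{align*}
\Theta A(\xi,\eta,\hbar)&=\int A(x,v,\hbar)\otimes\sL(\eta x+\xi v)\,dx\,dv\,[2n],\\
\Phi F(\xi,\hbar)&=\int F(x,\hbar)\otimes\sL(\xi x/\hbar)\,dx\,[n].
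\end{align*}
These are Fourier transforms, so they are equivalences
\[ \Theta:\D(\bG_V)\simeq\D(\bG_{V^\vee}),\qquad \Phi:\D(V\times\bG_m)\simeq\D(V^\vee\times\bG_m). \]
We claim that there are natural isomorphisms
\begin{equation}\label{eq:three}
\Theta A*\Theta B\simeq\Theta(A*B),\qquad
\Theta A*\Phi F\simeq\Phi(A*F),\qquad
\sigma\Theta A\simeq\sigma A.
\end{equation}
Each follows from base change, the projection formula, and the identity $\int\sL(\eta x)\,d\eta=\delta_0[-2n]$.

For the first, $\Theta A*\Theta B$ is the integral of $A(x_1,v_1)\otimes B(x_2,v_2)$ against the phase
\begin{multline*}
\eta_1x_1+\xi v_1+(\eta-\eta_1)x_2+(\xi-\hbar\eta_1)v_2\\
=\eta x_2+\xi(v_1+v_2)+\eta_1(x_1-x_2-\hbar v_2).
\end{multline*}
Integrating over $\eta_1$ imposes $x_1=x_2+\hbar v_2$, which gives $\Theta(A*B)$.
For the second, $A(x,v)\otimes F(x')$ is integrated against the phase
\[ \eta x+\xi v+(\xi-\hbar\eta)x'/\hbar=\xi(x'+\hbar v)/\hbar+\eta(x-x'), \]
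and integrating over $\eta$ imposes $x=x'$.
The third is Fourier inversion in the variable $x$.

From \eqref{eq:three} we obtain two isomorphisms $\Theta A*\Theta B*\Phi F\simeq\Phi(A*B*F)$, according to whether or not we use the first identity.
In the same way we obtain two isomorphisms $\sigma\Theta A\otimes\sigma\Theta B\simeq\sigma(A*B)$.
All four are induced by isomorphisms of integral kernels.
In each case the kernel is a shifted local system of rank one on a connected closed subvariety, so its automorphism group is $\Lambda^\times$.
The two isomorphisms in each pair therefore agree up to a constant, independent of $A$, $B$ and $F$.

By \eqref{eq:rep} and the Yoneda lemma, $\Theta J(F,G)\simeq J(\Phi F,\Phi G)$.
Taking symbols gives $M(F,G)\simeq M(\Phi F,\Phi G)$.
By the previous paragraph this respects composition up to a fixed constant, and we remove the constant by rescaling the isomorphism.

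If $F$ is pulled back from $V$, then $\Phi F$ is the pull-back of $\hat F$ along $(\xi,\hbar)\mapsto[\xi:\hbar]$.
This map extends to a morphism from the restriction of $\bG_{V^\vee}$ over $(V^\vee\times\A^1)\setminus\{0\}$ to $\bG_\infty$.
It satisfies the hypotheses of Lemma~\ref{lem:pull} and induces $q$ on the dual bundles.
The proposition follows.
\end{proof}

\section{The construction}\label{sec:con}

A category enriched in \'etale sheaves on a variety \emph{generates} a stack: take sections of the morphism sheaves, split idempotents, and stackify.
This does not change the morphism sheaves, and every object of the stack is locally a direct summand of a generator.

For $F,G\in\Perv(X)$ define a sheaf on $P^*X$ by
\[ \sHom^\mu(F,G)=R^0q_*\big(\sH^0M(F,G)|_{\dot T^*X}\big). \]
We define $\mPerv_X$ to be the stack generated by $\Perv(X)$ with these morphism sheaves and the composition \eqref{eq:comp}.
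The generator corresponding to $F$ is written $\mu F$.
The \emph{support} of an object is the support of its identity morphism.

We will use the following observation several times.
Let $f$ be an affine \'etale morphism of varieties.
Then $f_!$ is t-exact \cite[4.1.3]{BBD}.
Moreover the diagonal of $f$ is open and closed, so
\begin{equation}\label{eq:summand}
\text{the identity functor is a direct summand of }f^*f_!.
\end{equation}
Together with Lemma~\ref{lem:pull}, applied to $\bG_{X'}\to\bG_X$, this proves \ref{it:et}.

Since $q$ is smooth with connected fibres, $R^0q_*q^*=\id$ on sheaves.
So Proposition~\ref{prop:fourier} identifies $\mPerv_V$ with the stack $\sS$ on $V\times D$ generated by $\Perv(V^\vee)$ with the morphism sheaves $\sH^0M_\infty$.
It also shows that $q^*\sHom^\mu=\sH^0M|_{\dot T^*V}$.
This equality then holds for any $X$, by \eqref{eq:summand} and \'etale coordinates.
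With \eqref{eq:inertia} and Lemma~\ref{lem:depth}, this proves \ref{it:gen}.

By Lemma~\ref{lem:depth}, all supports have dimension at most $n-1$.
The same lemma gives the cases $c=1$ and $c=2$ of \ref{it:ext}: these are local statements about morphism sheaves, and they pass to direct summands.

Finally, $M$ is triangulated in each variable and sends pairs of perverse sheaves to $\D^{\ge0}$.
So $\sHom^\mu$ is left exact in each variable.
Hence, for a short exact sequence $0\to F'\to F\to F''\to0$,
\begin{equation}\label{eq:exact}
\mu F'=\ker(\mu F\to\mu F''),\qquad \mu F''=\operatorname{coker}(\mu F'\to\mu F)
\end{equation}
over every \'etale $\Omega$.
The same holds for the generators of $\sS$.

\section{Stationary phase}

In this section we work with the degeneration $\bG_\infty$, so that $U=V^\vee$ and $\gamma:V\times D\to D$.
For $T'$ \'etale over $T$, put $U'=T'\times_TU$.

Let $\sP$ be the inverse image on the \'etale site of $D$ of the stack $T'\mapsto\Perv(U')$.
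Its sections are the perverse sheaves on the punctured \'etale tubular neighbourhood of $D$.
Let $\Loc\subseteq\sP$ be the full substack of objects that are locally of the form $L[n]$ with $L$ a local system.
By \eqref{eq:summand}, the stack $\sP$ is generated by $\Perv(U)$ with the morphism sheaves
\[ \sH(F,G)=\sH^0\big(i^*j_*\RHom(F,G)\big)=\sH^0\big(i^*e^!J(F,G)\big). \]

Fix $F,G\in\Perv(U)$, and abbreviate $J=J(F,G)$, $M=M_\infty(F,G)$ and $\sM=\sH^0M$.
Note that $M\in\D^{\ge0}$, by Proposition~\ref{prop:fourier} and Lemma~\ref{lem:depth}.
We construct two maps
\[ R^0\gamma_!\sM\xrightarrow{\ \lambda\ }\sH(F,G)\xrightarrow{\ \mu\ }R^0\gamma_*\sM. \]
The symbol of the counit $e_*e^!J\to J$ is a map $\gamma^*i^*e^!J\to M$.
We obtain $\mu$ from it by adjunction.
Next, Fourier inversion gives $\gamma_!M\simeq i^*e^*J[-2n]$.
The cycle class $\cl:e_*\Lambda[-2n]\to\Lambda$ of the unit section gives a map $e^*J[-2n]\to e^!J$, and this induces $\lambda$.
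Thus $\lambda$ turns a microlocal morphism with support finite over $D$ into a morphism of sheaves.

\begin{lem}\label{lem:lambda}
After multiplying $\lambda$ by a nonzero constant, the following hold for local sections $a$ of $R^0\gamma_!\sM$ and composable local morphisms $u,u'$ between generators of $\sP$.
\begin{enumerate}[label={\em(\alph*)},ref={(\alph*)}]
\item\label{l:a} The map $\mu$ respects composition and identities, and
\[ \lambda\big(\mu(u)\,a\,\mu(u')\big)=u\,\lambda(a)\,u'. \]
\item\label{l:b} $\mu\lambda(a)=a$.
\item\label{l:c} Locally on $D$, the section $\lambda(a)$ is represented by a morphism on some $U'$ which, locally on $U'$, factors through a constant sheaf $\Lambda^r[n]$.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{l:a}
Represent $u:G\to G'$ by a morphism on $U'$.
It induces a morphism $J(F,G)\to J(F,G')$ on $\bG\times_{t,T}T'$.
This \'etale $\bG$-scheme contains $E\times_TT'$ and the unit section over $T'$.
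So $\lambda$ and $\mu$ can be computed on it, and they commute with the maps induced by $u$.

The map induced by $u$ on $M$ is composition with $\mu(u)$.
Indeed,
\[ e_*e^!J(G,G')*J(F,G)=t^*j_*\RHom(G,G')\otimes J(F,G), \]
and the composition map from this object to $J(F,G')$ is the tautological pairing.
The same argument applies to $u'$, with $s$ in place of $t$.
Identities are preserved by the definition of the unit.

\ref{l:b}
The composite $e_*e^*J[-2n]\to e_*e^!J\to J$ is $\id_J\otimes\cl$.
The unit section is transverse to $E$.
So the restriction of this map to $E$ is $\id\otimes\cl_0$, where $\cl_0$ is the cycle class of the zero section of $E$.
Its Fourier transform is a map $\gamma^*\gamma_!M\to M$, whose adjoint induces $\mu\lambda$.

As a natural transformation in $M\in\D(E^\vee)$, this map is induced by a morphism of kernels $\Lambda\to\Delta_*\Lambda$ on $E^\vee\times_DE^\vee$.
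That morphism is nonzero because $\cl_0$ is.
The map $\gamma^*\gamma_!M\to\gamma^*\gamma_*M\to M$ is induced by the restriction morphism between the same kernels.
Since $\Hom(\Lambda,\Delta_*\Lambda)=H^0(E^\vee,\Lambda)=\Lambda$, the two maps agree up to a nonzero constant.

\ref{l:c}
By construction, $\lambda(a)$ is represented by the image of a class in $H^0(U',e^*J[-2n])$.
Over $U$ we have
\[ e^*J[-2n]=\mathbb{D}F\otimes G[-2n]=\RHom(F,\Lambda[n])\otimes\RHom(\Lambda[n],G). \]
Both factors lie in $\D^{\ge0}$, since $F$, $G$ and $\Lambda[n]$ are perverse.
So locally on $U'$ the class is a sum of tensors $\beta\otimes\alpha$, with $\beta:F\to\Lambda[n]$ and $\alpha:\Lambda[n]\to G$.
By naturality in $F$ and $G$, the image of $\beta\otimes\alpha$ is $\alpha\circ\theta\circ\beta$, where $\theta$ is the endomorphism of $\Lambda[n]$ obtained from $\id\otimes\id$.
\end{proof}

By \ref{l:a}, $\mu$ extends to a morphism of stacks $\mu:\sP\to\gamma_*\sS$.
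By \eqref{eq:summand}, a short exact sequence in $\sP$ is locally a direct summand of one in $\Perv(U)$.
So \eqref{eq:exact} also holds for short exact sequences in $\sP$.

The next result plays the role of Laumon's principle of stationary phase \cite[\S2.3]{Lau}.

\begin{prop}[Stationary phase]\label{prop:phase}
Let $D'\to D$ be \'etale, and let $\sG\in\sS(V\times D')$ have support finite over $D'$.
Then there are an object $L\in\Loc(D')$ and an isomorphism $\sG\simeq\mu L$ such that
\[ \mu:\sHom(L,G)\to R^0\gamma_*\sHom(\sG,\mu G) \]
is bijective for every local object $G$ of $\sP$.
In particular, $\sG\mapsto L$ is a fully faithful functor.
\end{prop}

\begin{proof}
The stated property determines $L$ and the isomorphism up to unique isomorphism.
So we may work near a closed point $y\in D'$.

Let $C$ be the support of $\sG$, and let $z_1,\dots,z_r$ be its points over $y$.
Near $z_\nu$, the object $\sG$ is a direct summand of $\mu F_\nu$ for some $F_\nu\in\Perv(U)$.
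Put $F=\bigoplus F_\nu$.
The morphism sheaves into and out of $\sG$ are supported on $C$, which is finite over $D'$.
So the stalks at $y$ of their direct images are the products of their stalks at the $z_\nu$.
After replacing $D'$ by an \'etale neighbourhood of $y$, it follows that $\sG$ is a direct summand of $\mu F$ over all of $V\times D'$.

The corresponding idempotent $\epsilon$ is supported on $C$, so we may form $u=\lambda(\epsilon)$.
By Lemma~\ref{lem:lambda},
\[ \mu(u)=\epsilon,\qquad u^2=\lambda(\epsilon\,\mu(u))=\lambda(\epsilon^2)=u. \]
Let $L$ be the image of the idempotent $u$, so that $\mu L\simeq\sG$.
By Lemma~\ref{lem:lambda}\ref{l:c}, $L$ is represented by a perverse sheaf on some $U'$ which is locally a direct summand of $\Lambda^r[n]$ for some $r$.
Hence $L\in\Loc(D')$.

It suffices to prove bijectivity for a generator $G\in\Perv(U)$.
A morphism $L\to G$ is a morphism $w:F\to G$ with $wu=w$.
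A morphism $\sG\to\mu G$ is a morphism $a:\mu F\to\mu G$ with $a\epsilon=a$, and such an $a$ is supported on $C$.
For these $a$ and $w$ we have
\[ \lambda(a)u=\lambda(a\epsilon)=\lambda(a),\qquad \mu\lambda(a)=a,\qquad \lambda\mu(w)=\lambda(\mu(w)\epsilon)=wu=w. \]
So $\lambda$ is inverse to $\mu$.
\end{proof}

\section{Local systems along a divisor}

We keep the notation of the previous section, although here we only use that $T$ and $D$ are smooth.

\begin{prop}\label{prop:lef}
Let $D'\to D$ be \'etale, and let $Z\subseteq D'$ be closed of codimension at least $3$.
Then the restriction functor $\Loc(D')\to\Loc(D'\setminus Z)$ is an equivalence.
\end{prop}

The algebraization argument below is of the kind developed by Grothendieck \cite{SGA2} and Mich\`ele Raynaud \cite{Ray}.
We give it in full, since the formal modules that occur are not locally free.
We use Elkik's theorem \cite{Elk}, \cite[\S5.4]{GR} in the following form.
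If $R$ is noetherian and henselian along $\hbar$, with $\hbar$-adic completion $\hat R$, then base change is an equivalence
\begin{equation}\label{eq:elkik}
\FEt(R[1/\hbar])\simeq\FEt(\hat R[1/\hbar])
\end{equation}
between the categories of finite \'etale algebras.

\begin{proof}
Let $\sC$ be the inverse image on $D$ of the stack $T'\mapsto\FEt(U')$.
Since $\Lambda$ is finite, local systems are $\Lambda$-module objects in finite \'etale covers.
So it suffices to prove the statement for $\sC$.

The statement can be checked on strict localizations at points $y\in Z$, and we argue by induction on the codimension of $y$.
Let $A$ be the strict local ring of $T$ at $y$, with maximal ideal $\mathfrak m$ and dimension $d\ge4$.
Let $\hbar\in A$ be an equation of $D$, let $\hat A$ be the $\hbar$-adic completion, and let $W$ be the punctured spectrum of $A/\hbar$.
By induction, $\sC(W)\simeq\sC(W\setminus Z)$.
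It remains to show that
\begin{equation}\label{eq:local}
\FEt(A[1/\hbar])\to\sC(W)
\end{equation}
is an equivalence.

\emph{Step 1: formal algebras.}
An object of $\sC(W)$ is given, on finitely many \'etale charts, by finite covers that are \'etale away from $\hbar=0$.
On each chart let $B'$ be the normalization of the structure sheaf in the cover.
It is a coherent reflexive algebra, locally free away from $\hbar=0$.
The quotients $B'/\hbar^m$ descend to coherent $\sO/\hbar^m$-algebras $\sB_m$ on $W$.

The functor sending the object to the formal algebra $\sB=(\sB_m)$ is fully faithful.
Indeed, this is a local question, and on an affine chart it follows from \eqref{eq:elkik} applied to the henselization along $\hbar$.

\emph{Step 2: full faithfulness.}
Since $A/\hbar^m$ has depth at least $2$, we have $\varprojlim H^0(W,\sO/\hbar^m)=\hat A$.
A finite reflexive $\hat A$-module is the kernel of a map of finite free modules.
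By left exactness, it therefore equals the module of sections of its formal completion on $W$.
Apply this to the module of homomorphisms between two finite reflexive modules.
We find that formal completion on $W$ is fully faithful on finite reflexive $\hat A$-modules.
With \eqref{eq:elkik} and Step~1, this shows that \eqref{eq:local} is fully faithful.

\emph{Step 3: a finiteness statement.}
Fix an object of $\sC(W)$, with formal algebra $\sB$.
Put $H^\nu_m=H^\nu(W,\sB_m)$ and $H^\nu=\varprojlim_m H^\nu_m$.
We have exact sequences
\begin{equation}\label{eq:seq}
0\to\sB_r\xrightarrow{\hbar^m}\sB_{m+r}\to\sB_m\to0.
\end{equation}
The sheaf $\sB_1$ is torsion-free on $W$, so it embeds in a finite free module.
Hence each $H^0_m$ is a finite $A$-module.

We claim that there is an integer $b$ such that $H^1_{m+b}\to H^1_m$ has image of finite length for every $m$.
By local duality, $H^1_m=H^2_{\mathfrak m}(H^0_m)$ is the Matlis dual of $\Ext^{d-2}_A(H^0_m,A)$.
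So it suffices to show that
\begin{equation}\label{eq:ext}
\sExt^{d-2}(\sB_m,\sO)\to\sExt^{d-2}(\sB_{m+b},\sO)
\end{equation}
vanishes on the punctured spectrum of $A$.

On a chart, $B'$ is reflexive over regular local rings of dimension at most $d-1$, so $\sExt^{d-2}(B',\sO)=0$.
Therefore
\[ \sExt^{d-2}(B'/\hbar^m,\sO)=\sExt^{d-3}(B',\sO)/\hbar^m, \]
and \eqref{eq:ext} is multiplication by $\hbar^b$.
Now $d-3\ge1$, and $B'$ is locally free away from $\hbar=0$.
So $\sExt^{d-3}(B',\sO)$ is killed by a power of $\hbar$, and one power works for all the charts.
This proves the claim.

\emph{Step 4: algebraization.}
By \eqref{eq:seq}, the kernels of $\hbar:H^1_r\to H^1_{r+1}$ are quotients of $H^0_1$, with surjective transition maps.
So the sequence $H^1\xrightarrow{\hbar}H^1\to H^1_1$ is exact.
By Step~3, $H^1/\hbar H^1$ has finite length.
Since $H^1$ is $\hbar$-adically separated, it is a finite $\hat A$-module, and its $\hbar$-power torsion has finite length.

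Fix $m$.
The boundary maps $\delta_r:H^0_m\to H^1_r$ of \eqref{eq:seq} assemble into a map $\delta:H^0_m\to H^1$ whose image is killed by $\hbar^m$.
Hence $\ker\delta$ has finite colength in $H^0_m$.
The decreasing chain of submodules $\ker\delta_r=\operatorname{im}(H^0_{m+r}\to H^0_m)$ therefore stabilizes at $\ker\delta$.
So the system $(H^0_m)$ is Mittag-Leffler, and the ring $B=H^0$ satisfies $B/\hbar^mB=\ker\delta$.

It follows that $B$ is a finite $\hat A$-algebra whose formal completion on $W$ is $\sB$.
The double dual of $B$ has the same formal completion on $W$, so it equals $B$ by Step~2.
Thus $B$ is reflexive.

\emph{Step 5: purity.}
Let $\mathfrak p\ne(\hbar)$ be a prime of height one in $\hat A$.
The set $V(\mathfrak p,\hbar)$ has dimension $d-2>0$, so it meets $W$.
Comparing completions at a point of the intersection shows that $B$ is \'etale over $\mathfrak p$.
Comparing completions at the generic point of $W$ shows that $B$ is regular over $(\hbar)$.
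So $B$ is normal by Serre's criterion, and $B[1/\hbar]$ is \'etale over $\hat A[1/\hbar]$ by Zariski--Nagata purity.

By \eqref{eq:elkik}, $B[1/\hbar]$ descends to a finite \'etale $A[1/\hbar]$-algebra.
Let $B_0$ be the normalization of $A$ in it.
Since $A$ is excellent, $B_0\otimes_A\hat A$ is normal, and so it equals $B$.
The image of $B_0[1/\hbar]$ under \eqref{eq:local} thus has formal algebra $\sB$.
By Step~1 it is isomorphic to the given object.
\end{proof}

\section{Proofs of the remaining properties}

We first show that any support can locally be made finite over $D$.

\begin{lem}\label{lem:position}
Let $\Omega$ be \'etale over $P^*X$, let $C\subseteq\Omega$ be closed of dimension at most $n-1$, and let $z\in C$ be a closed point.
After replacing $\Omega$ by an \'etale neighbourhood of $z$, there are \'etale maps $D'\to D$ and $\Omega\to V\times D'$ with the following properties.
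The stack $\mPerv_X|_\Omega$ is the restriction of $\sS$.
The set $C$ maps isomorphically onto a closed subset $C_1$ which is finite over $D'$, and $C$ is the preimage of $C_1$.
\end{lem}

\begin{proof}
We may assume that $X$ and $\Omega$ are affine.
Let $z$ lie over $(x,[\xi])\in P^*X$.
Let $\tilde C\subseteq\dot T^*X$ be the cone over the closure of the image of $C$, so that $\dim\tilde C\le n$.

Choose generators $g_1,\dots,g_N$ of the algebra $\sO(X)$ that vanish at $x$, and a function $f_0$ with $df_0(x)=\xi$.
Let $Q$ be the span of the functions $g_\alpha^2$ and $g_\alpha^2g_\beta$.
At any point $x'\ne x$ some $g_\alpha$ is nonzero, and
\[ d(g_\alpha^2g_\beta)-g_\beta\,d(g_\alpha^2)=g_\alpha^2\,dg_\beta. \]
So the differentials of the elements of $Q$ span $T^*_{x'}X$.
Therefore the set of pairs $(h,x')\in Q\times(X\setminus\{x\})$ with $d(f_0+h)(x')\in\tilde C$ has dimension at most $\dim Q$.
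For general $h$, the function $f=f_0+h$ then has $df(x)=\xi$, and $df(x')\in\tilde C$ for only finitely many $x'$.

Complete $f$ to \'etale coordinates $X\to V$ near $x$.
By \ref{it:et} and \S\ref{sec:con}, $\mPerv_X$ is the restriction of $\sS$.
By the choice of $f$, the map $C\to D$ is quasi-finite at $z$.

Over the strict localization $D_{(y)}$ at the image $y$ of $z$, the scheme $C$ therefore has an open and closed part which contains $z$ and is finite and local.
This part is finite and unramified over $V\times D_{(y)}$, with trivial residue extension at its only closed point.
So it is a closed subscheme of $V\times D_{(y)}$.
Spread it out over an \'etale neighbourhood $D'$ of $y$, let $C_1$ be its image, and delete the rest of $C$ from $\Omega\times_DD'$.
The preimage of $C_1$ is \'etale over $C_1$, so the section $C$ is open in it.
We delete the rest of this preimage as well.
\end{proof}

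In the situation of the lemma, $\Omega$ and the complement of $C_1$ form a Nisnevich cover of $V\times D'$.
By gluing with the zero object, objects on $\Omega$ supported on $C$ are the same as objects on $V\times D'$ supported on $C_1$.
This remains true after deleting a closed subset of $C$.
So for local questions about such objects we may assume that $\Omega=V\times D'$, with $C$ finite over $D'$.

\emph{Proof of \ref{it:ab}.}
Let $a:\sG\to\sG'$ be a morphism.
We must show that it has a kernel and a cokernel, compatibly with restriction, and that its coimage and image agree.
These are local questions.
Apply Lemma~\ref{lem:position} to the union of the supports of $\sG$ and $\sG'$.
By Proposition~\ref{prop:phase}, we may then assume that $a=\mu(u)$ for a morphism $u:L\to L'$ of local systems.

Apply \eqref{eq:exact} to the two short exact sequences in which $\operatorname{im}u$ occurs.
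This shows that $\mu(\ker u)$ is a kernel of $a$, that $\mu(\operatorname{coker}u)$ is a cokernel, and that $\mu(\operatorname{im}u)$ is both the coimage and the image.
Exactness of $\mu$ on $\Perv(X)$ is again \eqref{eq:exact}.

\emph{Proof of \ref{it:supp}.}
One inclusion is contained in Lemma~\ref{lem:depth}.
Conversely, let $z\in\dot T^*X$ be a closed point such that $\mu F$ vanishes near $q(z)$.
Then the unit $\Lambda\to M(F,F)$ vanishes at $z$.
By \eqref{eq:comp}, $M(F,G)_z=0$ for every $G\in\D(X\times\bG_m)$.

Let $I'\subseteq I$ be an open subgroup.
Choose a finite separable cover $\pi$ of $\bP^1$ that has a point over $0$ with inertia group $I'$, and take $G=F\boxtimes\pi_*\Lambda|_{\bG_m}$.
Then $\RG(I',\mu\sHom(F,F)_z)$ is a direct summand of $M(F,G)_z$, so it vanishes.
The cohomology groups of $\mu\sHom(F,F)_z$ are finite, so we can choose $I'$ acting trivially on them.
It follows that $\mu\sHom(F,F)_z=0$.

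The same argument applies at all closed points near $z$.
Hence $z\notin\sing(F)$, by Theorem~\ref{thm:SXY}.

\emph{Proof of \ref{it:ext}.}
The cases $c=1$ and $c=2$ were proved in \S\ref{sec:con}.
Suppose that $\dim Z\le n-4$, and let $\sG\in\mPerv_X(\Omega\setminus Z)$.
By the case $c=2$, local extensions of $\sG$ are unique up to unique isomorphism, so they glue.
It therefore suffices to extend $\sG$ near a closed point of $Z$.

Let $C$ be the union of $Z$ and the closure of the support of $\sG$.
By Lemma~\ref{lem:position}, we may assume that $\Omega=V\times D'$, with $C$ finite over $D'$.
The set $Z_0=\gamma(Z)$ is closed in $D'$.
Since $\dim D'=n-1$, it has codimension at least $3$.

Over $D'\setminus Z_0$ the support of $\sG$ is finite.
So Proposition~\ref{prop:phase} gives an object $L\in\Loc(D'\setminus Z_0)$ with $\mu L\simeq\sG$ on $V\times(D'\setminus Z_0)$.
By Proposition~\ref{prop:lef}, $L$ extends to an object $\tilde L\in\Loc(D')$.
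The object $\mu\tilde L$ on $\Omega$ agrees with $\sG$ on $V\times(D'\setminus Z_0)$.
Its support is contained in $C\cup(V\times Z_0)$.

It remains to remove the part of $\mu\tilde L$ supported on $V\times Z_0$.
Put $Z_1=C\cap(V\times Z_0)$.
This set contains $Z$ and is finite over $Z_0$, so $\dim Z_1\le n-4$.
On $\Omega\setminus Z_1$, the closed sets $C$ and $V\times Z_0$ are disjoint.
So there $\mu\tilde L$ has an idempotent endomorphism which is $1$ near $C$ and $0$ near $V\times Z_0$.
By the case $c=2$, it extends to an idempotent on $\Omega$.
Let $\tilde\sG$ be its image.

On $\Omega\setminus Z_1$, both $\tilde\sG$ and $\sG$ are supported on $C\setminus Z_1$.
They agree on the open neighbourhood $V\times(D'\setminus Z_0)$ of that set, so they are isomorphic on $\Omega\setminus Z_1$.
By the case $c=2$ once more, the isomorphism extends to $\Omega\setminus Z$.
Thus $\tilde\sG$ extends $\sG$, which completes the proof of Theorem~\ref{thm:main}. \qed

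\section{Remarks}

Full faithfulness across codimension two uses only perversity and the dimension of the singular support.
Codimension three is needed at a single point, namely Step~3 of Proposition~\ref{prop:lef}, where it ensures that $\sExt^{d-3}(B',\sO)$ is a torsion sheaf.
We do not address whether the bound is optimal in characteristic $p$.

We have worked away from the zero section.
It can be included by adding a variable.
The bundle $T^*X$ embeds in $P^*(X\times\A^1)$ as the set of codirections $[\xi+d\tau]$ over $\tau=0$, where $\tau$ is the coordinate on $\A^1$.
By \ref{it:supp} and \cite[Lem.~2.5]{Bei}, the support of $\mu(F\boxtimes\delta_0)$ meets this set exactly in $\sing(F)$.

The finiteness of $\Lambda$ is used in Proposition~\ref{prop:lef}, to replace local systems by covers.
We make no claim for $\mathbf{Q}_\ell$-coefficients.

The stack $\mPerv_X$ is defined without any choice of coordinates.
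Its comparison with the Fourier transform in Proposition~\ref{prop:fourier} is the only case of a quantized contact transformation that the proof requires, and we have not treated general ones.

\end{document}
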